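\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\ba}{\mathbf a}
\newcommand{\bc}{\mathbf c}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\bs}{\mathbf s}
\newcommand{\tp}{^{\mathsf T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\title{Linear lower bounds for the covering density of\\
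Lee balls, $\ell_p$ balls and simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that every covering of $\Z^n$ by Lee balls of radius $r$ has
density at least $c\min\{n,r^2/n^2\}$, where $c>0$ is absolute. For
$r\ge n^{3/2}$ this determines the optimal density up to a factor of
order $\log n$. We also extend the linear lower bound of Coxeter, Few,
and Rogers for coverings of $\R^n$ from the Euclidean ball to every
$\ell_p$ ball with $1\le p<\infty$, and to the simplex. Consequently,
the largest abelian Cayley graphs of degree $2n$ and large diameter miss
the abelian Moore bound by a factor $n^{1+o(1)}$.
\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $B_n(r)=\{\bx\in\Z^n:\|\bx\|_1\le r\}$ be the \emph{Lee ball} of
radius $r$. It has
\[
 V_r(n)=\sum_{j\ge0}2^j\binom nj\binom rj
\]
points. A set $\cC\subseteq\Z^n$ is a \emph{covering Lee code} of radius
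$r$ if $\cC+B_n(r)=\Z^n$. Its \emph{density} is
$\delta(\cC)V_r(n)$, where
\[
 \delta(\cC)=\liminf_{m\to\infty}\frac{|\cC\cap[-m,m]^n|}{(2m)^n}.
\]
The density is the average number of balls containing a point. It is at
least one, and it equals one for a perfect code. We denote its infimum
by $\theta(n,r)$. For a convex body $Q\subset\R^n$, the infimum of
$\delta(\cC)\vol(Q)$ over all $\cC\subset\R^n$ with $\cC+Q=\R^n$ is the
\emph{translative covering density} $\theta(Q)$. Restricting $\cC$ to
lattices gives $\theta_L(Q)\ge\theta(Q)$.

Golomb and Welch~\cite{GW} conjectured that no perfect Lee code has
$n\ge3$ and $r\ge2$. Their evidence for large radii was geometric: a
large Lee ball resembles a cross-polytope, which does not tile. The
subsequent work is surveyed by Horak and Kim~\cite{HK}. Leung and
Zhou~\cite{LZ} settled the lattice case at radius two. Chen, Huang, and
Luo recently proved the conjecture for lattices~\cite{CHL1}, and then for
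arbitrary sets of centers~\cite{CHL2}. By compactness they deduce that
$\theta(n,r)\ge1+\varepsilon_{n,r}$ for some
$\varepsilon_{n,r}>0$~\cite[Corollary~1.2]{CHL2}. This leaves open how
far Lee balls are from tiling, and in particular whether $\theta(n,r)$
is bounded.

The corresponding question in $\R^n$ is classical. Rogers~\cite{Rogers}
proved that $\theta(Q)=O(n\log n)$ for every convex body. For the
Euclidean ball, Coxeter, Few, and Rogers~\cite{CFR} obtained the lower
bound $(e^{-3/2}+o(1))n$ from the Delone triangulation. Much less has
been known for the cross-polytope and the simplex. Xue and
Zong~\cite{XZ} showed that a lattice covering by $n$-dimensional
simplices has density at least $1+2^{-3n-7}$. In dimension three, lower
bounds slightly above one were found for translative coverings by
tetrahedra~\cite{LFZ} and octahedra~\cite{LLZ}. The exact lattice
densities of these two solids were recently determined by
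Xue~\cite{Xue} and by Lian and Xue~\cite{LX}. To our knowledge, no lower
bound tending to infinity with $n$ was available for simplices, or for
$\ell_p$ balls with a fixed $p\ne2$, even for lattice coverings.

Lattice coverings also govern the degree--diameter problem for abelian
groups, as developed by Wong and Coppersmith~\cite{WC} and by Dougherty
and Faber~\cite{DF}. Write $AC(2n,r)$ for the maximum number of vertices
of a simple abelian Cayley graph with degree $2n$ and diameter at most
$r$. The abelian Moore bound is $AC(2n,r)\le V_r(n)$. The main result
of~\cite{CHL1} lowers it by one for $n\ge3$ and $r\ge2$, and the true
maximum is left there as a separate problem.

Our main result shows that the loss is linear in the dimension once the
radius is large.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ such that, for all positive integers
$n$ and $r$,
\[
 \theta(n,r)\ge c\min\Bigl\{n,\frac{r^2}{n^2}\Bigr\}.
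\]
\end{theorem}

No linearity or periodicity is assumed. The same method applies to the
unit ball $B_p^n$ of $\ell_p^n$. The case $p=1$ is the cross-polytope,
and the exponent $p=\infty$ must be excluded because cubes tile.

\begin{theorem}\label{thm:lp}
For every $1\le p<\infty$ there is $c_p>0$ such that
$\theta(B_p^n)\ge c_pn$ for all $n$.
\end{theorem}

A separate and elementary argument treats the simplex, with an explicit
constant. Put $\Sigma_n(r)=\{\bz\in\Z_{\ge0}^n:z_1+\cdots+z_n\le r\}$.

\begin{theorem}\label{thm:simplex}
If $n,r\ge1$ and $\cC+\Sigma_n(r)=\Z^n$, then
\[
 \delta(\cC)\binom{r+n}n\ge
 \frac{n+1}{(1+1/n)^n}\cdot\frac r{r+n(n+1)}.
\]
Every $n$-dimensional simplex $\Delta$ satisfies
$\theta(\Delta)\ge(n+1)(1+1/n)^{-n}>(n+1)/e$.
\end{theorem}

By Rogers's bound, $\theta(B_p^n)$ and $\theta(\Delta)$ are thus
determined up to a factor $O(\log n)$, as was known for the Euclidean
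ball. The consequences for codes and graphs are as follows.

\begin{corollary}\label{cor:cayley}
There are absolute constants $c,C>0$ such that the following hold for
$n\ge2$ and $r\ge1$.
\begin{enumerate}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\item If $r\ge n^{3/2}$, then $cn\le\theta(n,r)\le Cn\log n$.
\item One has $AC(2n,r)\le C\,V_r(n)/\min\{n,r^2/n^2\}$. If $r$ is
sufficiently large in terms of $n$, then
\[
 \frac{c}{n(\log n)^{1+\log_2e}}\le\frac{AC(2n,r)}{V_r(n)}\le\frac Cn.
\]
\item An abelian Cayley digraph with $n$ generators and diameter at most
$r$ has at most $e\bigl(\frac1{n+1}+\frac nr\bigr)\binom{r+n}n$ vertices.
\end{enumerate}
\end{corollary}

The upper bound in (i) is standard, and the lower bound on $AC(2n,r)$ is
due to Dougherty and Faber~\cite{DF}, using a theorem of
Gritzmann~\cite{Gritzmann}. Theorem~\ref{thm:main} gives no information
when $r=O(n)$. We do not close the gap between $n$ and $n\log n$, and
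the constants $c$ and $c_p$ are not optimized.

The proof of Theorem~\ref{thm:main} finds an uncovered point in any
family of balls of small density. We restrict to a random
$k$-dimensional slice and smooth the distance to each center by the heat
flow. This raises a typical distance enough to free a random point from
all balls. We then undo the smoothing while following the minimum of a
potential. At a minimum the Hessian is positive semidefinite, and this
bounds the rate at which the smoothed distances can fall. Balls that
nearly contain the point are held back by a barrier. The barrier
succeeds as long as the density is less than a small multiple of $k$.

Several ingredients come from discrepancy theory. Treating the nearly
violated constraints separately is the idea of partial
coloring~\cite{Spencer,LM}. Barrier potentials were used for discrepancy
by Bansal, Laddha, and Vempala~\cite{BLV} and by Pesenti and
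Vladu~\cite{PV}. Lemma~\ref{lem:nikolov} is a form of Nikolov's
determinant argument~\cite{Nikolov}. Discrepancy bounds usually lose a
constant factor in the Gaussian exponent. We cannot afford this, because
the number of balls grows with the distance at exactly the rate at which
their tail probabilities decay. Proposition~\ref{prop:maximum} keeps the
exponent exact.

Section~\ref{sec:preliminaries} collects the results we quote and
reduces to periodic coverings. Section~\ref{sec:maximum} proves the
matrix inequality, the maximum principle, and the averaging and rounding
estimates. Section~\ref{sec:uniform} applies them to Lee balls and
$\ell_p$ balls. Section~\ref{sec:completion} treats simplices and
deduces Corollary~\ref{cor:cayley}.

\section{Preliminaries}\label{sec:preliminaries}

Logarithms are natural unless a base is shown, and $t_+=\max\{t,0\}$.
The letters $c$ and $C$ denote positive constants that may change from
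line to line. We write $g$ for a standard normal variable and
$\mathbf g$ for a standard normal vector. For symmetric matrices,
$D\preceq H$ means that $H-D$ is positive semidefinite.

The upper bounds of Rogers~\cite{Rogers} and Gritzmann~\cite{Gritzmann}
are needed only to show that our results are nearly sharp.

\begin{lemma}\label{lem:known-upper}
For $n\ge2$, every convex body $Q\subset\R^n$ satisfies
$\theta(Q)\le Cn\log n$. Moreover,
$\theta_L(B_1^n)\le Cn(\log n)^{1+\log_2e}$. Here $C$ is absolute.
\end{lemma}

We use the partial coloring lemma of Lovett and Meka~\cite{LM}. Their
statement gives coordinates arbitrarily close to $\pm1$, and the exact
form below follows by compactness.

\begin{lemma}\label{lem:known-coloring}
Let $\bx\in[-1,1]^m$, let $(\ba_\alpha)$ be a finite family in $\R^m$,
and let $t_\alpha\ge0$ satisfy
$\sum_\alpha e^{-t_\alpha^2/16}\le m/16$. Then some $\bx'\in[-1,1]^m$
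has at least $m/2$ coordinates in $\{-1,1\}$ and satisfies
$|\langle\ba_\alpha,\bx'-\bx\rangle|\le t_\alpha\|\ba_\alpha\|_2$ for
all $\alpha$.
\end{lemma}

It suffices to bound the density of periodic coverings.

\begin{lemma}\label{lem:periodic}
Let $\cC+Q$ cover $\Z^n$ or $\R^n$, where $Q$ is bounded, and let
$\varepsilon>0$. There is a covering $\cC'+Q$ of the same space such
that $\delta(\cC')\le\delta(\cC)+\varepsilon$ and $\cC'$ is invariant
under $N\Z^n$ for some positive integer $N$.
\end{lemma}
\begin{proof}
Take an integer $\rho$ with $Q\subseteq[-\rho,\rho]^n$. The centers in
$[-m-\rho,m+\rho]^n$ cover $[-m,m]^n$. Repeat them with period $N=2m$,
and let $m+\rho$ tend to infinity along a sequence that realizes the
lower limit.
\end{proof}

Volumes of balls will be estimated through sums of independent variables.

\begin{lemma}\label{lem:berry}
Let $\xi_1,\xi_2,\ldots$ be independent and identically distributed,
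with variance in $[1/M,M]$ and $\E|\xi_1-\E\xi_1|^3\le M$. Put
$S_j=\xi_1+\cdots+\xi_j$. There are $c,C,n_0$, depending only on $M$,
such that for $n\ge n_0$ and $j\ge n/2$,
\[
 \sup_a\Pr(a\le S_j\le a+1)\le\frac C{\sqrt n},\qquad
 \E\bigl[e^{S_n}\mathbf1_{S_n\le\E S_n}\bigr]\ge\frac{c\,e^{\E S_n}}{\sqrt n}.
\]
\end{lemma}
\begin{proof}
By the Berry--Esseen theorem, the distribution function of $S_j$ is
within $C_0/\sqrt n$ of the normal one with the same mean and variance.
This gives the first bound. It also shows that, for $1\le L\le\sqrt n$,
the event $\E S_n-L<S_n\le\E S_n$ has probability at least
$(c_0L-2C_0)/\sqrt n$. Here $c_0$ and $C_0$ depend only on $M$. Fixing
$L$ with $c_0L\ge2C_0+1$ gives the second bound.
\end{proof}

\section{Matrix inequalities and a maximum principle}\label{sec:maximum}

The results of this section concern arbitrary finite families of
constraints. Coverings enter only in Section~\ref{sec:uniform}.

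\subsection{Diagonal minorants}

We first bound the trace of a diagonal matrix lying below a given
positive semidefinite matrix. The argument is Nikolov's~\cite{Nikolov}.

\begin{lemma}\label{lem:nikolov}
Let $D$ be a diagonal matrix of order $s$, and let $W$ be positive
semidefinite with eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ and order
at least $s$. Suppose that $D\preceq M\tp WM$, where each column of $M$
has squared norm at most $a$. Then
$\tr D\le a(\lambda_1+\cdots+\lambda_s)$.
\end{lemma}
\begin{proof}
Passing to a principal submatrix, we may assume that the diagonal
entries satisfy $d_1\ge\cdots\ge d_s>0$. Let $M_j$ consist of the first
$j$ columns of $M$. Write $M_j=UR$, where $U$ has orthonormal columns and
$R$ is square. Interlacing and Hadamard's inequality give
\[
 d_1\cdots d_j\le\det(M_j\tp WM_j)=\det(U\tp WU)\det(M_j\tp M_j)
 \le\prod_{i\le j}(a\lambda_i).
\]
For nonincreasing positive sequences, domination of all initial products
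implies domination of the sums, by Weyl's majorization lemma.
\end{proof}

The next lemma adds a few rank-one terms, possibly with very large
coefficients, while keeping the constant in front of the main term close
to one.

\begin{lemma}\label{lem:matrix}
Let $K\ge1$ and $0<\kappa\le1$. Let $D$ be diagonal and $H$ positive
semidefinite, both of order $k$. Suppose that
\[
 D\preceq H+\sum_\alpha\pi_\alpha\mu_\alpha\ba_\alpha\ba_\alpha\tp,
\]
where $(\pi_\alpha)$ is a probability vector, $\mu_\alpha\ge0$, and
$\sum_ia_{\alpha i}^6\le Kk$ for each $\alpha$. Then
\[
 \tr D\le(1+\kappa)\tr H+\frac{20}\kappa\sqrt{Kk}\,\|\mu\|_2.
\]
\end{lemma}
\begin{proof}
Put $\nu_i=\sum_\alpha\pi_\alpha a_{\alpha i}^2$. By convexity,
$\sum_i\nu_i^3\le Kk$. Partition the coordinates into
$I_0=\{i:\nu_i\le1\}$ and $I_j=\{i:2^{j-1}<\nu_i\le2^j\}$ for $j\ge1$.
Then $|I_j|\le8^{1-j}Kk$ for all $j\ge0$.

Fix $j$, and let $D_j$ and $H_j$ be the principal submatrices on $I_j$.
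For $i\in I_j$, let the $i$th column of $M$ be
\[
 \Bigl(\mathbf e_i,\ \bigl(\sqrt{\kappa2^{-j}\pi_\alpha}\,
 a_{\alpha i}\bigr)_\alpha\Bigr),
\]
where $\mathbf e_i$ is the standard basis vector of $\R^{I_j}$. Put
$W=H_j\oplus\operatorname{diag}(2^j\mu_\alpha/\kappa)$. The columns have
squared norm at most $1+\kappa$, and the hypothesis gives
$D_j\preceq M\tp WM$. Any $|I_j|$ of the numbers $\mu_\alpha$ have sum
at most $|I_j|^{1/2}\|\mu\|_2$. Lemma~\ref{lem:nikolov} therefore yields
\[
 \tr D_j\le(1+\kappa)\tr H_j+\frac2\kappa\,2^j|I_j|^{1/2}\|\mu\|_2.
\]
Now sum over $j$, using $\sum_j\tr H_j=\tr H$ and
$\sum_{j\ge0}2^j8^{(1-j)/2}<10$.
\end{proof}

\subsection{The potential and the barrier}

For $v\in\R$ and $\tau\ge0$, define
\[
 f(v)=\frac1{e^{v/2}+e^{2v}},\qquad P(\tau,v)=\E f(v+\sqrt\tau\,g).
\]
Primes on $P$ denote derivatives in $v$, so that $\partial_\tau P=P''/2$.

\begin{lemma}\label{lem:potential}
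One has $P/2\le-P'\le2P$ and $0\le P''\le4P$. Moreover,
\[
 P(\tau,v)\ge\frac{e^{\tau/8}}{30}\quad(v\le1),\qquad
 \int_\R e^vP(\tau,v)\,dv\le3e^{\tau/2}.
\]
\end{lemma}
\begin{proof}
With $u=e^{2v}f(v)\in(0,1)$, differentiation gives
\[
 -\frac{f'}f=\frac12+\frac{3u}2\in[\tfrac12,2],\qquad
 \frac{f''}f=\frac14-\frac{3u}4+\frac{9u^2}2\in(0,4].
\]
These bounds pass to $P$ by averaging. Since $f(v)\ge e^{-v/2}/2$ for
$v\le0$, we have
\[
 P(\tau,0)\ge\tfrac12\E\bigl[e^{-\sqrt\tau g/2}\mathbf1_{g\le0}\bigr]
 \ge\tfrac14e^{\tau/8}.
\]
For $v\le1$, it follows that
$P(\tau,v)\ge P(\tau,1)\ge e^{-2}P(\tau,0)\ge e^{\tau/8}/30$. Finally,
the integral equals $e^{\tau/2}\int e^vf(v)\,dv$, and
$e^vf(v)\le\min\{e^{v/2},e^{-v}\}$.
\end{proof}

The barrier is $B(v)=(1-v)_+^3/v^2$ for $v>0$, with $B(v)=+\infty$ for
$v\le0$. It is twice continuously differentiable on $(0,\infty)$. For
$0<v<1$ and $y=(1-v)/v$, one has $-B'=3y^2+2y^3$ and
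$vB''=6y+12y^2+6y^3$. Using $6y\le3+3y^2$ for the first inequality
below, and separating $v\le1/2$ from $v>1/2$ for the second, we obtain
\begin{equation}\label{eq:barrier}
 0\le B''(v)\le\frac{5(1+|B'(v)|)}v,\qquad
 \frac1{v^2}\le8\bigl(1+B(v)\bigr)\qquad(0<v<1).
\end{equation}

Let $\T$ be a product of $k$ circles, each with its arc length
parameter. A function on $\T$ is \emph{separable}, with constants
$L_1,\ldots,L_k$, if it has the form $F(\bx)=\sum_i\varphi_i(x_i)$ with
each $\varphi_i$ being $L_i$-Lipschitz. For $K\ge1$, we call it
\emph{$K$-regular} if
\[
 \sigma^2:=\frac1k\sum_iL_i^2\ge\frac1K,\qquad\frac1k\sum_iL_i^6\le K.
\]
H\"older's inequality then gives $\sigma^2\le K$. Define the smoothing
\[
 F^t(\bx)=\E F\bigl(\bx+\sqrt{t/k}\,\mathbf g\bigr)\qquad(t\ge0).
\]
For $t>0$ this function is smooth, its Hessian $\nabla^2F^t$ is diagonal,
$|\partial_iF^t|\le L_i$, and $\partial_tF^t=\tr(\nabla^2F^t)/(2k)$.

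The following proposition turns a small value of the smoothed potential
into a point at which all constraints hold up to a constant.

\begin{proposition}\label{prop:maximum}
Let $K\ge1$, $T=8K\log(30k)$, and $\beta_0=192K^2$. Let $(F_\alpha)$ be a
finite nonempty family of $K$-regular separable functions on $\T$.
Suppose that some $\bx_0\in\T$ satisfies
\begin{equation}\label{eq:initial}
 \sum_\alpha P\bigl(\sigma_\alpha^2T,F_\alpha^T(\bx_0)\bigr)\le10^{-10}\,\frac kK.
\end{equation}
Then there is $\bx\in\T$ such that the numbers
$v_\alpha=F_\alpha(\bx)+\beta_0$ are all positive and
$\sum_\alpha f(v_\alpha)\le k$.
\end{proposition}
\begin{proof}
For $0\le t\le T$, put
\[
 \kappa=e^{-t/(32K)},\qquad w=\kappa^{-4}=e^{t/(8K)},\qquad
 v_\alpha(t,\bx)=F_\alpha^t(\bx)+\beta_0\kappa,
\]
and define
\[
 \Phi(t,\bx)=\sum_\alpha\bigl(P(\sigma_\alpha^2t,v_\alpha)+wB(v_\alpha)\bigr).
\]
This is a continuous function from $[0,T]\times\T$ to $(0,+\infty]$. We
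abbreviate $P(\sigma_\alpha^2t,v_\alpha)$ and $B(v_\alpha)$ to
$P_\alpha$ and $B_\alpha$, and likewise for their derivatives. Since
$\sigma_\alpha^2\ge1/K$, Lemma~\ref{lem:potential} gives
\begin{equation}\label{eq:near}
 P_\alpha\ge w/30,\qquad|P_\alpha'|\ge w/60\qquad\text{whenever }v_\alpha\le1.
\end{equation}

At $(T,\bx_0)$, hypothesis~\eqref{eq:initial} and the monotonicity of
$P$ give $\sum_\alpha P_\alpha\le10^{-10}k/K$. At this time $w/30=k$, so
\eqref{eq:near} forces every $v_\alpha$ to exceed one, and the barrier
terms vanish. The compact set $\{\Phi\le10^{-10}k/K\}$ is therefore
nonempty. Let $t$ be the least time occurring in it. If $t=0$, the
proposition follows.

Suppose that $t>0$, and let $\bx$ minimize $\Phi(t,\cdot)$. All
$v_\alpha$ are positive at $(t,\bx)$, so $\Phi$ is twice continuously
differentiable nearby. We show that $\partial_t\Phi(t,\bx)>0$, which
contradicts the minimality of $t$. All quantities below are evaluated at
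$(t,\bx)$. Put
\[
 \ba_\alpha=\nabla F_\alpha^t,\qquad
 \gamma_\alpha=|P_\alpha'|+w|B_\alpha'|,\qquad
 \Gamma=\sum_\alpha\gamma_\alpha>0,\qquad
 D=\sum_\alpha\gamma_\alpha\nabla^2F_\alpha^t.
\]
The matrix $D$ is diagonal. Both $P$ and $B$ are nonincreasing in $v$,
the weight $w$ increases with $t$, and
$\frac d{dt}(\beta_0\kappa)=-6K\kappa$. The two heat equations therefore
give
\begin{equation}\label{eq:time}
 \partial_t\Phi\ge\frac12\sum_\alpha\sigma_\alpha^2P_\alpha''
 -\frac{\tr D}{2k}+6K\kappa\Gamma.
\end{equation}

Let $\cN=\{\alpha:v_\alpha<1\}$ and
$H=\sum_\alpha P_\alpha''\ba_\alpha\ba_\alpha\tp$. Then
$\tr H\le k\sum_\alpha\sigma_\alpha^2P_\alpha''$. The Hessian of
$\Phi(t,\cdot)$ is positive semidefinite at $\bx$, which says that
\[
 D\preceq H+\sum_{\alpha\in\cN}wB_\alpha''\ba_\alpha\ba_\alpha\tp.
\]
If $\cN$ is empty, then $\tr D\le\tr H$, and \eqref{eq:time} is already
positive. Otherwise put, for $\alpha\in\cN$,
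\[
 b=\sum_{\alpha\in\cN}(1+|B_\alpha'|),\qquad
 \pi_\alpha=\frac{1+|B_\alpha'|}b,\qquad
 \mu_\alpha=\frac{5wb}{v_\alpha}.
\]
By \eqref{eq:barrier}, $wB_\alpha''\le\pi_\alpha\mu_\alpha$. Combining
\eqref{eq:barrier} with \eqref{eq:near} also gives
\[
 wb\le60\Gamma,\qquad
 \sum_{\alpha\in\cN}\frac1{v_\alpha^2}\le8\sum_{\alpha\in\cN}(1+B_\alpha)
 \le\frac{240\,\Phi}w.
\]
Since $w^{-1/2}=\kappa^2$, it follows that
$\|\mu\|_2\le300\,\Gamma\kappa^2\sqrt{240\,\Phi}$.
Lemma~\ref{lem:matrix} now yields
\[
 \frac{\tr D}{2k}\le\frac{1+\kappa}2\sum_\alpha\sigma_\alpha^2P_\alpha''
 +3000\sqrt{240}\;\kappa\Gamma\sqrt{\frac{K\Phi}k}.
\]
The last term is at most $\kappa\Gamma$, because $K\Phi/k\le10^{-10}$.
Also $\sigma_\alpha^2P_\alpha''\le8K|P_\alpha'|\le8K\gamma_\alpha$ by
Lemma~\ref{lem:potential}. Substitution into \eqref{eq:time} gives
\[
 \partial_t\Phi\ge(6K-4K-1)\kappa\Gamma>0,
\]
as required.
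\end{proof}

\subsection{Averaging and rounding}

We will verify \eqref{eq:initial} by averaging over the coordinates
outside a slice.

\begin{lemma}\label{lem:averaging}
Let $S$ be a random variable with $\Pr(a\le S\le a+1)\le q$ for all $a$.
Then, for $\tau\ge0$ and $u\in\R$,
\[
 \E\bigl[e^SP(\tau,u+S)\bigr]\le23\,q\,e^{\tau/2-u}.
\]
\end{lemma}
\begin{proof}
If $j\le u+S<j+1$, the monotonicity of $P$ gives
\[
 e^SP(\tau,u+S)\le e^{j+1-u}P(\tau,j)\le e^{2-u}\int_{j-1}^je^vP(\tau,v)\,dv.
\]
Sum over $j\in\Z$, and use Lemma~\ref{lem:potential} and $3e^2<23$.
\end{proof}

The bound on $\sum f(v_\alpha)$ in Proposition~\ref{prop:maximum} allows
us to pass from a real point to a lattice point.

\begin{lemma}\label{lem:rounding}
Let $\bx\in[-1,1]^k$, $\ba_\alpha\in[-1,1]^k$, and $v_\alpha\ge0$, where
the family is finite and $\sum_\alpha f(v_\alpha)\le k$. There is
$\bx'\in\{-1,1\}^k$ such that
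\[
 |\langle\ba_\alpha,\bx'-\bx\rangle|\le C\sqrt k\,(1+\sqrt{v_\alpha})
 \qquad\text{for all }\alpha,
\]
with an absolute constant $C$.
\end{lemma}
\begin{proof}
For $v\ge0$ one has $f(v)\ge e^{-2v}/2$, so
$\sum_\alpha e^{-2v_\alpha}\le2k$. When $m\ge1$ coordinates lie outside
$\{-1,1\}$, apply Lemma~\ref{lem:known-coloring} to these coordinates
with $t_\alpha=4\sqrt{2v_\alpha+\log(32k/m)}$. The $\alpha$th inner
product changes by at most $t_\alpha\sqrt m$, and the number of such
coordinates drops to at most $m/2$. Repeat until none remain. As
$m\log(32k/m)$ increases on $(0,k]$, the total change is at most
\[
 4\sum_{j\ge0}\sqrt{2^{-j}k}\,\sqrt{2v_\alpha+(j+5)\log2}
 \le C\sqrt k\,(1+\sqrt{v_\alpha}).\qedhere
\]
\end{proof}

\section{Uniform lower bounds}\label{sec:uniform}

In both applications, Lemma~\ref{lem:averaging} produces a factor of the
form $e^{\tau/2}$, which is a power of $k$. The essential point is that
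the smoothing cancels this factor up to a constant.

\subsection{Lee balls}

For the Lee distance, the cancellation comes from a one-dimensional
integral.

\begin{lemma}\label{lem:smoothing}
For $\varepsilon>0$,
\[
 \int_\R\exp\bigl(-\E|z+\varepsilon g|\bigr)\,dz
 <2\exp\bigl(-\varepsilon^2/2+\varepsilon^3\bigr).
\]
\end{lemma}
\begin{proof}
By symmetry, $\E|z+\varepsilon g|=|z|+h(z)$, where
$h(z)=\E(\varepsilon|g|-|z|)_+$. One has $0\le h\le\varepsilon$,
$\int h=\varepsilon^2$, and
$\int|z|h(z)\,dz=\varepsilon^3\E|g|^3/3\le\varepsilon^3$. Using
$e^{-h}\le1-h+h^2/2$ and $1-|z|\le e^{-|z|}\le1$, we bound the integral
by
\[
 2-\int h+\int|z|h+\frac12\int h^2
 \le2-\varepsilon^2+\frac32\varepsilon^3
 <2\Bigl(1-\frac{\varepsilon^2}2+\varepsilon^3\Bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Since $\theta(n,r)\ge1$, we may assume that $r\ge n$ and that $n$ exceeds
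a large absolute constant. Define $\lambda$ by $\sinh\lambda=n/r$, so
that $0<\lambda\le n/r\le1$, and put
\[
 k=\bigl\lfloor\min\{n/2,\lambda^{-2}\}\bigr\rfloor\ge1.
\]
By Lemma~\ref{lem:periodic}, it suffices to show that a covering code
$\cC$ invariant under $N\Z^n$ has density $\theta=\delta V_r(n)\ge ck$,
where $\delta=\delta(\cC)$. We may replace $N$ by any multiple, so we
take it even and as large as needed.

Let $X_1,\ldots,X_n$ be independent, with
$\Pr(X_i=j)=e^{-\lambda|j|}/Z$ for $j\in\Z$. Here
$Z=\coth(\lambda/2)\ge2/\lambda$. The variables $\xi_i=\lambda|X_i|$ have
mean $\lambda/\sinh\lambda$ and variance
$\lambda^2\cosh\lambda/\sinh^2\lambda\in[1/2,2]$. They also satisfy
$\Pr(\xi_i>t)\le2e^{-t}$. Thus Lemma~\ref{lem:berry} applies with an
absolute $M$. Since $\E S_n=\lambda r$, it gives
\begin{equation}\label{eq:lee-volume}
 V_r(n)=Z^n\,\E\bigl[e^{S_n}\mathbf1_{S_n\le\lambda r}\bigr]
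 \ge c\,n^{-1/2}Z^ne^{\lambda r}.
\end{equation}

Take $K=1$ in Proposition~\ref{prop:maximum}, so that $T=8\log(30k)$ and
$\beta_0=192$. Put $b=\beta_0+C_1$, where the absolute constant $C_1$ is
fixed below. Let $\T=(\R/\lambda N\Z)^k$. For
$\by=(y_{k+1},\ldots,y_n)\in(\Z/N\Z)^{n-k}$ and each center $\bc$ modulo
$N$, define a function on $\T$ by
\[
 F_{\bc}(\bx)=\sum_{i\le k}\dist(x_i-\lambda c_i,\lambda N\Z)
 +\lambda\sum_{i>k}\dist(y_i-c_i,N\Z)-\lambda r-b.
\]
It is separable with all $L_i=1$, hence $1$-regular with $\sigma=1$. The
covering property says that
\begin{equation}\label{eq:lee-cover}
 \min_{\bc}F_{\bc}(\bx)\le-b\qquad\text{for every }\bx\in\lambda\Z^k.
\end{equation}

We claim that \eqref{eq:initial} fails for every $\by$ and $\bx_0$.
Otherwise, take the point $\bx$ and the numbers $v_{\bc}>0$ given by
Proposition~\ref{prop:maximum}. Since $N$ is even, every $F_{\bc}$ is
affine on a closed cell of the grid $\lambda\Z^k$ containing $\bx$, with
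partial derivatives $\pm1$. Identify this cell with $[-1,1]^k$ and apply
Lemma~\ref{lem:rounding}. As $\lambda\sqrt k\le1$, we obtain a vertex
$\bx'$ of the cell with
\[
 |F_{\bc}(\bx')-F_{\bc}(\bx)|\le C(1+\sqrt{v_{\bc}})<v_{\bc}+C_1
 \qquad\text{for all }\bc.
\]
The last inequality fixes $C_1$. Thus
$F_{\bc}(\bx')>-\beta_0-C_1=-b$ for every $\bc$, contrary to
\eqref{eq:lee-cover}. This proves the claim.

Now average the left side of \eqref{eq:initial} over uniform $\by$ and
$\bx_0$. Put $\varepsilon=\sqrt{T/k}$ and
$\psi(z)=\E\dist(z+\varepsilon g,\lambda N\Z)$. There are $\delta N^n$
centers modulo $N$, and each has the same average contribution.
Extending the resulting sum over $(\Z/N\Z)^{n-k}$ to $\Z^{n-k}$, we get
\[
 10^{-10}k\le\frac\delta{\lambda^k}\int_\T\sum_{\bz\in\Z^{n-k}}
 P\Bigl(T,\ \sum_{i\le k}\psi(x_i)-\lambda r-b+\lambda\|\bz\|_1\Bigr)\,d\bx.
\]
With $u=\sum_{i\le k}\psi(x_i)-\lambda r-b$, the inner sum equals
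$Z^{n-k}\E[e^{S_{n-k}}P(T,u+S_{n-k})]$. Lemmas~\ref{lem:berry}
and~\ref{lem:averaging} therefore give
\[
 k\le C\delta\,n^{-1/2}Z^{n-k}e^{\lambda r}\,e^{T/2}
 \Bigl(\frac1\lambda\int_{-\lambda N/2}^{\lambda N/2}e^{-\psi(z)}\,dz\Bigr)^k.
\]
On the interval of integration, $\psi(z)\ge|z|-\varepsilon$. As
$N\to\infty$, the last integral thus converges to the one in
Lemma~\ref{lem:smoothing}, by dominated convergence. For large $N$, its
factor in the display is consequently at most
\[
 (2/\lambda)^k\exp\bigl(-T/2+T^{3/2}k^{-1/2}\bigr)\le CZ^ke^{-T/2},
\]
because $T^{3/2}k^{-1/2}$ is bounded for $k\ge1$. Together with
\eqref{eq:lee-volume}, this gives
\[
 k\le C\delta\,n^{-1/2}Z^ne^{\lambda r}\le C\delta V_r(n)=C\theta.
\]
Since $k\ge\frac14\min\{n,r^2/n^2\}$, the theorem follows.
\end{proof}

\subsection{The balls of $\ell_p^n$}

For $p>1$, the slope of $|z|^p$ is neither constant nor bounded. We
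truncate it, and we confine the slice to a small box on which each slope
is nearly constant.

Fix $1\le p<\infty$. In this subsection constants may depend on $p$, and
$n$ is large in terms of $p$. Put
\[
 k=\lfloor n/2\rfloor,\qquad h=n^{-1/4},\qquad A=\log^2n,\qquad
 \Lambda=pA^{p-1}.
\]
For $u\ge0$, let $\eta(u)=p\min\{u,A\}^{p-1}$, with $\eta\equiv1$ if
$p=1$. Define
\[
 \varphi(z)=\int_0^{|z|}\eta(u)\,du,\qquad
 Z=\int_\R e^{-|z|^p}dz,\qquad\widetilde Z=\int_\R e^{-\varphi(z)}dz.
\]
The function $\varphi$ is $\Lambda$-Lipschitz and satisfies
$|z|-1\le\varphi(z)\le|z|^p$. It equals $|z|^p$ for $|z|\le A$ and is at
least $|z|$ for $|z|\ge A$. Hence $Z\le\widetilde Z\le Z+2e^{-A}$, and
\begin{equation}\label{eq:truncation}
 \widetilde Z^k\le2Z^k.
\end{equation}

Let $\zeta:\R/4h\Z\to[-h,h]$ be the triangle wave with slopes $\pm1$.
For $z\in\R$, put
\[
 \psi_z(s)=\varphi(z+\zeta(s)),\qquad
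 L(z)=\eta(|z|+h),\qquad\ell(z)=\eta\bigl((|z|-h)_+\bigr).
\]
Then $\ell(z)\le|\psi_z'|\le L(z)\le\Lambda$ almost everywhere. Write
$\psi_{z,\tau}(s)=\E\psi_z(s+\sqrt\tau\,g)$, and let $\E_s$ denote the
uniform average over the circle. The next lemma replaces
Lemma~\ref{lem:smoothing}.

\begin{lemma}\label{lem:lp-smoothing}
If $T=O(\log n)$ and $\varepsilon^2=T/k$, then
\[
 I:=\int_\R e^{\varepsilon^2L(z)^2/2}\;\E_s\,e^{-\psi_{z,\varepsilon^2}(s)}\,dz
\]
satisfies $I^k\le4Z^k$ for large $n$.
\end{lemma}
\begin{proof}
Fix $z$, omit it from the notation, and put
$J(\tau)=\E_se^{-\psi_\tau(s)}$. For $\tau>0$, the heat equation and
integration by parts on the circle give
\[
 J'(\tau)=-\tfrac12\E_s\bigl[\psi_\tau''e^{-\psi_\tau}\bigr]
 =-\tfrac12\E_s\bigl[(\psi_\tau')^2e^{-\psi_\tau}\bigr].
\]
The oscillation of $\psi_\tau$ is at most $2h\Lambda$. Hence the
probability density $e^{-\psi_\tau}/J(\tau)$, taken with respect to the
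uniform measure, is at most two.

The derivative $\psi'$ changes sign at no more than four points, namely
the two folds of $\zeta$ and the solutions of $z+\zeta(s)=0$. Suppose
that $s$ is farther than $\varepsilon\log n$ from these points and that
$0<\tau\le\varepsilon^2$. Since $\Pr(|g|>\log n)\le1/n$, we have
$|\psi_\tau'(s)|\ge\ell-2\Lambda/n$, and so
$\psi_\tau'(s)^2\ge\ell^2-4\Lambda^2/n$. The remaining points have
uniform measure at most $2\varepsilon(\log n)/h$. Therefore
\[
 -\frac{2J'(\tau)}{J(\tau)}\ge
 \ell^2-\frac{4\Lambda^2}n-\frac{4\Lambda^2\varepsilon\log n}h
 \ge\ell^2-n^{-1/5}.
\]
Integrate over $0<\tau\le\varepsilon^2$. As
$\varepsilon^2\Lambda^2=o(1)$, we obtain
\[
 e^{\varepsilon^2L^2/2}J(\varepsilon^2)
 \le J(0)\bigl(1+\varepsilon^2(L^2-\ell^2+n^{-1/5})\bigr).
\]
Now integrate over $z$. We have $\int J(0)\,dz=\widetilde Z$ and
$J(0)\le1$. Since $\eta^2$ is nondecreasing and bounded by $\Lambda^2$,
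we also have $\int(L^2-\ell^2)\,dz\le4h\Lambda^2$. Thus
$I\le\widetilde Z\bigl(1+O(\varepsilon^2n^{-1/5})\bigr)$. Finally,
$k\varepsilon^2n^{-1/5}=o(1)$, and \eqref{eq:truncation} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lp}]
Densities are at least one, so we may assume that $n$ is large. Consider
the dilate $Q=\{\bz:\sum_i|z_i|^p\le n/p\}$ of $B_p^n$. If $X$ has
density $e^{-|z|^p}/Z$, then $\E|X|^p=1/p$. Lemma~\ref{lem:berry},
applied to independent copies of $|X|^p$, gives
\begin{equation}\label{eq:lp-volume}
 \vol(Q)\ge c\,n^{-1/2}Z^ne^{n/p}.
\end{equation}
Let $\cC+Q=\R^n$ be a covering invariant under $N\Z^n$, with
$\delta=\delta(\cC)$ and $\theta=\delta\vol(Q)$. We assume that
$\theta\le c_pn$ for a sufficiently small $c_p\le1$ and derive a
contradiction. By Lemma~\ref{lem:periodic}, this proves the theorem.

Let $Y$ have density $e^{-\varphi}/\widetilde Z$. We have
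$L(z)\le p(|z|+1)^{p-1}$ everywhere, $L(z)\ge1$ for $|z|\ge1$, and
$|z|-1\le\varphi(z)\le|z|^p$. Hence there is $K\ge2$, depending only on
$p$, with
\begin{equation}\label{eq:moments}
 \E L(Y)^2\ge2/K,\qquad\E L(Y)^6\le K/2.
\end{equation}
Take $T$ and $\beta_0$ from Proposition~\ref{prop:maximum} for this $K$,
and let $\T=(\R/4h\Z)^k$.

Choose $\by$ uniformly in $[0,N)^n$. For every nonnegative measurable
function $\Psi$,
\begin{equation}\label{eq:mean}
 \E\sum_{\bc\in\cC}\Psi(\by-\bc)=\delta\int_{\R^n}\Psi(\bz)\,d\bz.
\end{equation}
For a center $\bc$, put $\bz=\by-\bc$ and
\[
 F_{\bc}(\bs)=\sum_{i\le k}\psi_{z_i}(s_i)+\sum_{i>k}|z_i|^p-\frac np-\beta_0
 \qquad(\bs\in\T).
\]
This function is separable with constants $L(z_1),\ldots,L(z_k)$. The
point $\by+(\zeta(s_1),\ldots,\zeta(s_k),0,\ldots,0)$ is covered, and
$\varphi(z)\le|z|^p$. Consequently,
\begin{equation}\label{eq:lp-cover}
 \min_{\bc}F_{\bc}(\bs)\le-\beta_0\qquad\text{for every }\bs\in\T.
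\end{equation}
Call $\bc$ \emph{relevant} if $\min_{\bs}F_{\bc}(\bs)\le0$. A relevant
center satisfies
\begin{equation}\label{eq:relevant}
 \sum_{i\le k}\varphi(z_i)+\sum_{i>k}|z_i|^p\le\frac np+\beta_0+kh\Lambda.
\end{equation}
Thus the relevant centers form a finite nonempty set, and
\eqref{eq:lp-cover} remains true when restricted to them.

We first show that all relevant centers are likely to be regular. If
$z_1,\ldots,z_k$ are independent copies of $Y$, then \eqref{eq:moments}
and Hoeffding's inequality show that $K$-regularity fails with
probability at most $2\exp(-2kK^{-2}\Lambda^{-12})$. By \eqref{eq:mean}
and \eqref{eq:relevant}, the expected number of relevant centers whose
function is not $K$-regular is therefore at most
\[
 2\delta\,\widetilde Z^kZ^{n-k}
 \exp\Bigl(\frac np+\beta_0+kh\Lambda-\frac{2k}{K^2\Lambda^{12}}\Bigr).
\]
By \eqref{eq:truncation} and \eqref{eq:lp-volume}, the quantity
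$\delta\widetilde Z^kZ^{n-k}e^{n/p}$ is at most
$C\sqrt n\,\theta\le Cn^{3/2}$. Since $kh\le n^{3/4}$ and $\Lambda$ is a
constant times a power of $\log n$, this expectation tends to zero.

Next choose $\bs$ uniformly in $\T$, independently of $\by$, and put
$\varepsilon^2=T/k$. We have
\[
 \sigma_{\bc}^2T=\varepsilon^2\sum_{i\le k}L(z_i)^2,\qquad
 F_{\bc}^T(\bs)=\sum_{i\le k}\psi_{z_i,\varepsilon^2}(s_i)
 +\sum_{i>k}|z_i|^p-\frac np-\beta_0.
\]
Apply \eqref{eq:mean}, and integrate first over $z_{k+1},\ldots,z_n$
using Lemmas~\ref{lem:berry} and~\ref{lem:averaging}. The remaining
integral factors over the first $k$ coordinates. This gives
\[
 \E\sum_{\bc\in\cC}P\bigl(\sigma_{\bc}^2T,F_{\bc}^T(\bs)\bigr)
 \le C\delta\,n^{-1/2}Z^{n-k}e^{n/p}\,I^k\le C\theta,
\]
where the last step uses Lemma~\ref{lem:lp-smoothing} and
\eqref{eq:lp-volume}.

If $c_p$ is small enough, Markov's inequality shows that this sum is at
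most $10^{-10}k/K$ with probability at least $1/2$. Hence there are
$\by$ and $\bs$ for which the functions of the relevant centers are all
$K$-regular and satisfy \eqref{eq:initial}.
Proposition~\ref{prop:maximum} gives a point of $\T$ at which all these
functions exceed $-\beta_0$. This contradicts \eqref{eq:lp-cover}.
\end{proof}

\section{Simplices and completion of the proof}\label{sec:completion}

It remains to treat simplices and to derive the consequences for codes
and graphs.

\subsection{Coverings by simplices}

Here the order structure replaces the maximum principle. We enlarge the
simplices slightly, and then leave each one through its nearest facet.

\begin{proof}[Proof of Theorem~\ref{thm:simplex}]
By Lemma~\ref{lem:periodic}, we may assume that $\cC$ is periodic. Put
$s=\lfloor r/n\rfloor$ and $R=r+s$. For $\bz\in\Z^n$, set
$z_0=R-z_1-\cdots-z_n$. Then $\bz\in\Sigma_n(R)$ if and only if
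$z_0,\ldots,z_n\ge0$. Define $m(\bz)=1+\min_{0\le i\le n}z_i$ on
$\Sigma_n(R)$, and $m(\bz)=0$ elsewhere. We claim that
\begin{equation}\label{eq:simplex-local}
 \sum_{\bc\in\cC}m(\bx-\bc)\ge s+1\qquad(\bx\in\Z^n).
\end{equation}

Suppose that the sum is at most $s$. Assign each $\bc$ with
$\bz=\bx-\bc\in\Sigma_n(R)$ to an index $i\in\{0,\ldots,n\}$ that
minimizes $z_i$. Let $t_i$ be the sum of $m(\bx-\bc)$ over the centers
assigned to $i$, and then increase $t_0$ so that $t_0+\cdots+t_n=s$.
Each of these centers has $z_i<t_i$ for its assigned index.

On the other hand, the point $\bx-(t_1,\ldots,t_n)$ lies in
$\bc+\Sigma_n(r)$ for some $\bc\in\cC$. For this center,
$\bz=\bx-\bc$ satisfies $z_i\ge t_i$ for $1\le i\le n$, and
\[
 z_0\ge R-r-(t_1+\cdots+t_n)=t_0.
\]
Thus $\bz\in\Sigma_n(R)$ and $z_i\ge t_i$ for every $i$, a
contradiction. This proves \eqref{eq:simplex-local}.

Averaging \eqref{eq:simplex-local} over a period gives
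$\delta(\cC)\sum_{\bz}m(\bz)\ge s+1>r/n$. Counting the points with
$\min_iz_i\ge j$, we find
\[
 \sum_{\bz}m(\bz)=\sum_{0\le j\le R/(n+1)}\binom{R+n-j(n+1)}n.
\]
For $j\ge1$, bound the term $\binom Mn$ by the mean of
$\binom Mn,\ldots,\binom{M+n}n$. These ranges of upper indices are
disjoint and lie below $R+n$. Hence
\[
 \sum_{\bz}m(\bz)\le\binom{R+n}n+\frac1{n+1}\binom{R+n}{n+1}
 =\binom{R+n}n\Bigl(1+\frac R{(n+1)^2}\Bigr).
\]
Since $R\le r(1+1/n)$, the right side is at most
\[
 \Bigl(1+\frac1n\Bigr)^n\binom{r+n}n\Bigl(1+\frac r{n(n+1)}\Bigr).
\]
This proves the first assertion.

For the second, affine invariance allows us to take
$\Delta=\{\bz\in\R_{\ge0}^n:\sum_iz_i\le1\}$. Dilate a periodic covering
of density $\theta$ by a positive integer $r$, and round every
coordinate of every center upward. The result is a covering of $\Z^n$ by
translates of $\Sigma_n(r)$, with at most $\theta\,n!/r^n$ centers per
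lattice point. Apply the first assertion and let $r\to\infty$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of Corollary~\ref{cor:cayley}]
(i) The lower bound is Theorem~\ref{thm:main}. For $r\le n^2$, the
greedy covering bound of Lov\'asz~\cite{Lovasz}, applied on a large
discrete torus, gives
\[
 \theta(n,r)\le1+\log V_r(n)\le1+n\log(2r+1)\le Cn\log n.
\]
For $r>n^2$, cover $\R^n$ by translates of $(r-n/2)B_1^n$ and round the
centers to nearest lattice points. This gives a covering Lee code of
radius $r$. The unit cubes centered at the points of $B_n(r)$ lie in
$(r+n/2)B_1^n$, so
\[
 \theta(n,r)\le\Bigl(\frac{r+n/2}{r-n/2}\Bigr)^n\theta(B_1^n)\le Cn\log n
\]
by Lemma~\ref{lem:known-upper}.

(ii) For $r<5n$, the first bound follows from $AC(2n,r)\le V_r(n)$. Let
$r\ge5n$. Consider a Cayley graph of an abelian group $G$ with degree
$2n$ and diameter at most $r$. Its connection set has $m$ inverse pairs
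and $2(n-m)$ involutions, for some $0\le m\le n$. The involutions
generate a subgroup $G_0$ of order at most $4^{n-m}$. The inverse pairs
define a homomorphism $\Z^m\to G/G_0$ that maps $B_m(r)$ onto $G/G_0$,
so its kernel is a covering Lee code. With $V_r(0)=\theta(0,r)=1$, we
obtain
\[
 |G|\le\frac{4^{n-m}V_r(m)}{\theta(m,r)}.
\]
For $0\le l<n$, the inequality $\binom{l+1}{j+1}\ge\binom lj$ gives
\[
 V_r(l+1)\ge\sum_{j=0}^l2^{j+1}\binom lj\binom r{j+1}
 \ge\frac{2(r-l)}{l+1}V_r(l)\ge8V_r(l).
\]
Hence $|G|\le2^{m-n}V_r(n)/\theta(m,r)$. If $m\ge n/2$, apply
Theorem~\ref{thm:main}. If $m<n/2$, use $2^{m-n}\le2/n$ and
$\theta(m,r)\ge1$. This proves the upper bounds.

For the lower bound we recall the construction of~\cite{DF}. Let
$\mathbf b_1,\ldots,\mathbf b_n$ be a basis of a lattice covering by
$B_1^n$ with the density in Lemma~\ref{lem:known-upper}. Round each
$(r-a)\mathbf b_i$ to an integer vector, where $a$ is a constant, and
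let $\mathcal L$ be the lattice that these vectors generate. A
fundamental parallelepiped of the original lattice is covered by a fixed
finite set of translates. Rounding therefore increases the covering
radius by an amount bounded independently of $r$. For a suitable $a$ and
all large $r$, it follows that $\mathcal L+B_n(r)=\Z^n$. As $r\to\infty$,
the density of this covering tends to that of the original one, and the
minimum norm of $\mathcal L$ tends to infinity. The Cayley graph of
$\Z^n/\mathcal L$ with generators $\pm\mathbf e_i$ then has degree $2n$,
diameter at most $r$, and the required order.

(iii) The generators define a homomorphism $\Z^n\to G$ that maps
$\Sigma_n(r)$ onto $G$. Its kernel $\cC$ satisfies
$\cC+\Sigma_n(r)=\Z^n$ and $\delta(\cC)=1/|G|$. The bound follows from
Theorem~\ref{thm:simplex} and $(1+1/n)^n<e$.
\end{proof}

\end{document}
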